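\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Uniqueness for operators of mixed order]{On the integral systems related to Sobolev inequalities of mixed order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the positive finite energy solution of $-\Delta u+(-\Delta)^{\alpha}u+u=u^{p}$ is unique up to translation and nondegenerate, in every dimension, for every $0<\alpha<1$ and every subcritical $p$. More generally, we treat the subcritical system $Lu=v^{q}$, $Lv=u^{p}$, where $L-1$ is any positive combination of fractional Laplacians of order at most two. For $pq>1$ its positive solutions are radial and its ground state is unique. If also $p,q\geq1$, it has no other positive solution.
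\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq1$, $0<s_{1}<\dots<s_{l}=s\leq1$, $a_{1},\dots,a_{l}>0$ and
\[
L=1+\sum_{j=1}^{l}a_{j}(-\Delta)^{s_{j}}\quad\text{on }\R^{n}.
\]
Let $K$ be the convolution kernel of $L^{-1}$. We write $Kf=K\ast f$, $\langle f,g\rangle=\int fg\,dx$ and $|f|_{a}=|f|_{L^{a}(\R^{n})}$. For $p,q>0$ put $\beta=\frac{1}{p+1}$, $\gamma=\frac{1}{q+1}$ and $\delta=1-\beta-\gamma$. The Sobolev inequality for $L$, in its Hardy-Littlewood-Sobolev form, says that
\begin{equation}
|\langle f,Kg\rangle|\leq S\,|f|_{\frac{p+1}{p}}|g|_{\frac{q+1}{q}}\label{sob}
\end{equation}
whenever
\begin{equation}
0<\delta<2s/n.\label{range}
\end{equation}
Here $S$ denotes the best constant. The condition $\delta>0$ is the same as $pq>1$. After a normalization, nonnegative maximizers $f=u^{p}$, $g=v^{q}$ satisfy
\begin{equation}
u=Kv^{q},\quad v=Ku^{p},\label{sys}
\end{equation}
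that is, $Lu=v^{q}$ and $Lv=u^{p}$. By a \emph{solution} we mean a nonnegative pair satisfying (\ref{sys}) with $0\neq u\in L^{p+1}(\R^{n})$. For a solution, $N=\int u^{p+1}=\langle u^{p},Kv^{q}\rangle=\int v^{q+1}$, and (\ref{sob}) gives $N^{-\delta}\leq S$. We call it a \emph{ground state} if equality holds. When $p=q$, the system contains the equation
\begin{equation}
Lu=u^{p}.\label{eq}
\end{equation}

For $L=1-\Delta$, uniqueness for (\ref{eq}) is Kwong's theorem \cite{K}. Uniqueness for the system was obtained recently, by Cassani and Romani for $p,q>1$ and in \cite{M} for $pq>1$ (see the account in \cite{M}). For $L=1+(-\Delta)^{s}$, the ground state of (\ref{eq}) is unique and nondegenerate by \cite{FL,FLS}; see \cite{FW} for general positive solutions on the line. Much less is known when two orders are present. For $L=1-\Delta+(-\Delta)^{\alpha}$ and $n=1$, Su, Zhang and Zhang \cite{SZZ} proved uniqueness and nondegeneracy among solutions of Morse index one, and among all positive solutions if $\alpha\geq\frac12$. They left the case $\alpha<\frac12$ open. For $n\geq2$ the only result we know of, also described in \cite{SZZ}, concerns ground states with $\alpha$ near $0$ or $1$. Our purpose is to settle this problem for all $n$, $\alpha$ and $p$, and to treat the nonlocal systems with it.

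\begin{theorem}\label{main}
Assume $p,q>0$ satisfy (\ref{range}). Then every solution of (\ref{sys}) is continuous, and $u,v$ are radial and strictly decreasing about a common point. Moreover:
\begin{enumerate}
\item[(i)] Up to translation, there is exactly one ground state.
\item[(ii)] If $p,q\geq1$, then every solution is a ground state, and the solutions $\varphi,\psi\in L^{2}(\R^{n})$ of
\begin{equation}
\varphi=K(qv^{q-1}\psi),\quad\psi=K(pu^{p-1}\varphi)\label{lin}
\end{equation}
are the linear combinations of $(\partial_{i}u,\partial_{i}v)$, $1\leq i\leq n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
If $p>1$ and $(n-2s)p<n+2s$, then up to translation (\ref{eq}) has exactly one positive solution $u\in H^{s}(\R^{n})$. The kernel of $L-pu^{p-1}$ in $H^{s}(\R^{n})$ is spanned by $\partial_{1}u,\dots,\partial_{n}u$. In particular this holds for $L=1-\Delta+(-\Delta)^{\alpha}$, $0<\alpha<1$.
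\end{corollary}

When $\min\{p,q\}<1$ we do not exclude radial solutions other than the ground state, and we do not prove nondegeneracy.

For the symmetry we use an idea of Hang \cite{H}, who dealt with exponents below one in the Hardy-Littlewood-Sobolev system. Instead of linearizing the difference of two solutions, he regarded the quantities to be compared as Lebesgue norms and applied Minkowski's inequality. In Section \ref{sec3} we follow his argument. In Section \ref{sec4} we consider two radial functions. We compare their norms on concentric balls, and Minkowski's inequality shows that the comparison passes through (\ref{sys}) (Proposition \ref{comp}). This replaces the total positivity used in \cite{Lu,XZZ} for Riesz kernels of order at least two, which is not available here. On the line, for instance, it would require $K$ to be log-concave, and this fails whenever $L$ is nonlocal.

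Given two solutions, the comparison produces a third one which is flatter than both and log-convex in $|x|^{2}$. In Section \ref{sec5} we show by a Pohozaev identity that all three coincide. Section \ref{sec6} is about (\ref{lin}). The pairing of a scaling identity with an inequality for integrals over balls appears in \cite{XZZ} for the Choquard equation. It also appears in \cite{CW} for a quadratic system, where the inequality comes from complete monotonicity in $|x|^{2}$.

From now on we assume (\ref{range}). By symmetry we may also assume $p\geq q$, so that $p>1$.

\section{The kernel and boundedness\label{sec2}}

In this section we record the facts about $K$ that will be needed. Let $H_{t}$ be the heat kernel. We call $J$ \emph{admissible} if
\[
J=\int_{0}^{\infty}m(t)H_{t}\,dt,\qquad m(t)=\int_{(0,\infty)}e^{-\mu t}d\varrho(\mu),
\]
where $\varrho$ is a nonzero positive measure and $m\in L^{1}(0,\infty)$. Such a $J$ is positive, integrable, radial and strictly decreasing. It is a superposition of the fundamental solutions of $\mu-\Delta$, and these are subharmonic away from the origin. Let $\overline{J}(r,\rho)=\overline{J}(\rho,r)$ be the mean of $J(x-y)$ over $|x|=r$, $|y|=\rho$. It follows that
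\begin{equation}
r\mapsto\overline{J}(r,\rho)\text{ is nondecreasing on }[0,\rho).\label{sub}
\end{equation}
In particular, if a radial $h\geq0$ vanishes on $B_{r}$, then $Jh$ is radially nondecreasing on $\overline{B}_{r}$. For $\tau>0$ we put $J^{\tau}(x)=\tau^{-n}J(x/\tau)$.

\begin{proposition}\label{kernel}
$K$ is admissible, $\int K=1$, and $K\in L^{a}$ if $1\leq a<\infty$ and $1-\frac1a<\frac{2s}{n}$. There is an admissible $M$ such that in each of these spaces
\begin{equation}
\frac{d}{d\tau}\Big|_{\tau=1}K^{\tau}=2(M\ast K-sK).\label{dil}
\end{equation}
\end{proposition}

\begin{proof}
We use the characterization of Stieltjes functions (\cite[Corollary 7.4]{SSV}). Suppose $F$ is holomorphic on $\mathbb{C}\setminus(-\infty,0]$ and positive on $(0,\infty)$, $\operatorname{Im}F\leq0$ on the upper half plane, $F(0+)<\infty$ and $F(+\infty)=0$. Then $F(z)=\int_{(0,\infty)}(z+\mu)^{-1}d\varrho(\mu)$ for a positive measure $\varrho$. Hence $F(|\xi|^{2})$ is the Fourier transform of an admissible kernel.

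Put $s_{0}=0$, $a_{0}=1$ and $\Phi(z)=\sum_{j=0}^{l}a_{j}z^{s_{j}}$. The criterion applies to $1/\Phi$, so $K$ is admissible and $\int K=1$. Since $m$ is decreasing, $tm(t)/e\leq1/\Phi(1/t)\leq t^{s}/a_{l}$. Together with $|H_{t}|_{a}\leq t^{-\frac n2(1-\frac1a)}$ this gives $K\in L^{a}$. Next,
\[
\Psi(z):=s-\frac{z\Phi'(z)}{\Phi(z)}=\sum_{i=1}^{l}\frac{s_{i}-s_{i-1}}{1+R_{i}(z)},\qquad R_{i}(z)=\frac{\sum_{j\geq i}a_{j}z^{s_{j}}}{\sum_{j<i}a_{j}z^{s_{j}}}.
\]
If $\arg z=\theta\in(0,\pi)$, the numerator of $R_{i}$ has argument in $[s_{i}\theta,\theta]$ and the denominator has argument in $[0,s_{i-1}\theta]$. So $\operatorname{Im}R_{i}>0$. As $\Psi(0+)=s$ and $\Psi(+\infty)=0$, the function $\Psi(|\xi|^{2})$ is the Fourier transform of an admissible $M$. By taking Fourier transforms we check that
\[
K^{\tau}-K=2\int_{1}^{\tau}(M\ast K-sK)^{t}\,\frac{dt}{t}.
\]
The integrand is continuous with values in $L^{a}$, and (\ref{dil}) follows.
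\end{proof}

Fix $\delta_{0}$ with $\delta<\delta_{0}<\min\{1,2s/n\}$. By Young's inequality,
\begin{equation}
K:L^{a}\rightarrow L^{b}\text{ is bounded if }1\leq a\leq b\leq\infty\text{ and }\tfrac1a-\tfrac1b\leq\delta_{0}.\label{young}
\end{equation}

\begin{proposition}\label{reg}
If $(u,v)$ is a solution, then $u,v$ are positive, continuous and tend to zero at infinity. If $q\geq1$, then also $u,v\in L^{1}\cap H^{1}$.
\end{proposition}

\begin{proof}
For $0\leq\theta\leq1$ let $\theta'=\max\{\theta-(\delta_{0}-\delta),0\}$. We have
\[
\theta(1-\beta)-\theta'\gamma=\theta\delta+(\theta-\theta')\gamma\in[0,\delta_{0}].
\]
So $u\in L^{(p+1)/\theta}$ implies $v\in L^{(q+1)/\theta'}$, and the same holds with $(u,p)$ and $(v,q)$ exchanged. Starting at $\theta=1$ we reach $u,v\in L^{\infty}$ in finitely many steps. Since $K\in L^{1}$, the functions $u,v$ are uniformly continuous, and therefore vanish at infinity.

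Let $q\geq1$. If $u\in L^{t}$, then $v\in L^{\max\{t/p,1\}}$ and $u\in L^{\max\{t/(pq),1\}}$. Iterating, we get $u,v\in L^{1}$. Finally, $K$ maps $H^{t}$ to $H^{t+2s}$, and powers at least one preserve the nonnegative functions in $H^{t}\cap L^{\infty}$ for $0\leq t\leq1$. Hence $u,v\in H^{1}$.
\end{proof}

\section{Each solution has a center of symmetry\label{sec3}}

Here we run the moving plane method in the integral form of \cite{CLO}, with the estimate of \cite{H} taking care of the case $q<1$.

\begin{proposition}\label{sym}
For any solution, $u$ and $v$ are radial and strictly decreasing about a common point.
\end{proposition}

\begin{proof}
Choose $\theta$ with $\max\{1,1/q\}\leq\theta<p$. Let $\Sigma_{\lambda}=\{x_{1}<\lambda\}$, let $x_{\lambda}$ be the reflection of $x$ in $\partial\Sigma_{\lambda}$, and in this proof write $u_{\lambda}(x)=u(x_{\lambda})$. For $x\in\Sigma_{\lambda}$,
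\begin{equation}
v_{\lambda}(x)-v(x)=\int_{\Sigma_{\lambda}}\big(K(x-y)-K(x_{\lambda}-y)\big)\big(u_{\lambda}^{p}-u^{p}\big)(y)\,dy.\label{refl}
\end{equation}
The kernel here is positive, and there is a similar formula for $u_{\lambda}-u$. Put
\[
\mathcal{B}_{\lambda}=\{x\in\Sigma_{\lambda}:u_{\lambda}>u\},\qquad\omega=\sup_{\Sigma_{\lambda}}(u_{\lambda}-u)^{+},
\]
and $X=K(u_{\lambda}^{p}\chi_{\mathcal{B}_{\lambda}})$, $Y=K(u^{p}\chi_{\mathcal{B}_{\lambda}})$. On $\Sigma_{\lambda}$ we have $v_{\lambda}\leq X+(v-Y)$, $X\geq Y$ and $v-Y\geq0$. The concavity of $t^{1/\theta}$ and then Minkowski's inequality give
\[
v_{\lambda}^{1/\theta}-v^{1/\theta}\leq X^{1/\theta}-Y^{1/\theta}\leq\Big(K\big[(u_{\lambda}^{p/\theta}-u^{p/\theta})^{\theta}\chi_{\mathcal{B}_{\lambda}}\big]\Big)^{1/\theta}\leq\frac{p}{\theta}\,\varepsilon(\lambda)^{1/\theta}\omega,
\]
where $\varepsilon(\lambda)=|K(u_{\lambda}^{p-\theta}\chi_{\mathcal{B}_{\lambda}})|_{\infty}$. Because $q\theta\geq1$ and $v$ is bounded,
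\[
\omega\leq\sup_{\Sigma_{\lambda}}(v_{\lambda}^{q}-v^{q})^{+}\leq C\sup_{\Sigma_{\lambda}}(v_{\lambda}^{1/\theta}-v^{1/\theta})^{+}\leq C\varepsilon(\lambda)^{1/\theta}\omega,
\]
with $C$ independent of $\lambda$. Thus $\mathcal{B}_{\lambda}$ is empty when $\varepsilon(\lambda)$ is small. This is so for large $\lambda$, since $u$ vanishes at infinity.

Let $\lambda_{0}$ be the infimum of those $\lambda$ such that $\mathcal{B}_{\lambda'}=\emptyset$ for all $\lambda'\geq\lambda$. It is finite, as $u$ is positive and vanishes at infinity. For $\lambda\geq\lambda_{0}$, (\ref{refl}) and its companion show that either $u_{\lambda}\equiv u$ or $u_{\lambda}<u$ throughout $\Sigma_{\lambda}$. Suppose the second alternative holds at $\lambda_{0}$. Then $\chi_{\mathcal{B}_{\lambda}}\rightarrow0$ a.e.\ as $\lambda\rightarrow\lambda_{0}$. By (\ref{young}), for any $R$,
\[
\varepsilon(\lambda)\leq\sup_{|x|\geq R}u_{\lambda}^{p-\theta}+C|\mathcal{B}_{\lambda}\cap B_{R}|^{\delta_{0}}.
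\]
So $\varepsilon(\lambda)\rightarrow0$ as $\lambda\rightarrow\lambda_0$, against the definition of $\lambda_{0}$. Hence $u_{\lambda_{0}}\equiv u$.

For $\lambda>\lambda_{0}$ the first alternative would make $u$ periodic in $x_{1}$. So $u$ is strictly decreasing in $x_{1}$ for $x_{1}\geq\lambda_{0}$, and every maximum point of $u$ lies on $\partial\Sigma_{\lambda_{0}}$. The direction was arbitrary, so the claim for $u$ follows. The claim for $v$ follows from (\ref{refl}).
\end{proof}

In what follows all solutions are centered at the origin.

\section{Construction of a flatter solution\label{sec4}}

In this section we find, for two given solutions, a third one which is comparable with both. Let $\mathcal{R}$ be the set of positive, continuous, radial and nonincreasing functions on $\R^{n}$. We write $f(r)$ for the value on $|x|=r$. Let $\mathcal{C}$ consist of those $f\in\mathcal{R}$ for which $\log f(\sqrt{\rho})$ is convex in $\rho>0$. Both classes are closed under positive powers.

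\begin{proposition}\label{heat}
$K$ preserves $\mathcal{R}$ and $\mathcal{C}$. If $f\in\mathcal{R}$ is not constant, then for each $R$ there is $c_{R}>0$ such that
\begin{equation}
Kf(r')-Kf(r)\geq c_{R}(r^{2}-r'^{2})\quad\text{for }0\leq r'\leq r\leq R.\label{strict}
\end{equation}
\end{proposition}

\begin{proof}
Fix $t>0$, and put $z=|x|^{2}/4t$ and $h(y)=e^{-y}f(\sqrt{4ty})$. The usual expansion of the noncentral chi-square distribution reads
\[
H_{t}f(x)=e^{-z}\phi(z),\quad\phi(z)=\sum_{j\geq0}c_{j}\frac{z^{j}}{j!},\quad c_{j}=\frac{1}{\Gamma(j+\frac n2)}\int_{0}^{\infty}h(y)y^{j+\frac n2-1}dy.
\]
The gamma distributions increase strictly with their parameter. So $c_{j}>c_{j+1}$ for nonconstant $f$, and $(e^{-z}\phi)'\leq-e^{-z}(c_{0}-c_{1})$. Integration against $m(t)dt$ gives (\ref{strict}).

Let $f\in\mathcal{C}$. Then $h$ is log-convex and decreases to zero, so $h'^{2}\leq hh''$ a.e. With $d\omega=y^{j+\frac n2+1}dy/\Gamma(j+\frac n2+2)$, Fubini's theorem gives
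\[
c_{j+2}=\int h\,d\omega,\quad c_{j+1}=\int|h'|\,d\omega,\quad c_{j}\geq\int h''\,d\omega.
\]
By the Cauchy-Schwarz inequality, $c_{j+1}^{2}\leq c_{j}c_{j+2}$ (a classical moment inequality, cf.\ \cite{KPB}). A second application gives $\phi'^{2}\leq\phi\phi''$. Thus $H_{t}f\in\mathcal{C}$. Integrals of log-convex functions are log-convex, so $Kf\in\mathcal{C}$.
\end{proof}

For $f,g\in\mathcal{R}$ we say that $g$ is \emph{flatter} than $f$, and write $f\preceq g$, if $\int_{B_{r}}g\big/\int_{B_{r}}f$ is nondecreasing in $r$. Equivalently,
\[
\sigma_{f}\leq\sigma_{g},\quad\text{where }\sigma_{f}(r)=\frac{|B_{r}|f(r)}{\int_{B_{r}}f}.
\]
The relation is unchanged if $f$ or $g$ is multiplied by a positive constant. It is the reversed hazard rate order of probability theory \cite{SS}, and is related to the comparison of mass concentration used for nonlocal equations in \cite{VV}. We note that
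\begin{equation}
f\preceq g\ \text{ implies }\ f^{a}\preceq g^{a}\quad\text{for }a\geq1.\label{power}
\end{equation}
To see this, fix $r$ and normalize so that $f(r)=g(r)$. Then $\int_{B_{t}}(f-g)\geq0$ for $t=r$, and hence for $t\leq r$. Since $g^{a-1}$ is nonincreasing, $\int_{B_{r}}(f^{a}-g^{a})\geq a\int_{B_{r}}g^{a-1}(f-g)\geq0$. This means $\sigma_{f^{a}}(r)\leq\sigma_{g^{a}}(r)$.

There is no such implication for $a<1$. The second case of the next proposition lets us avoid those powers.

\begin{proposition}\label{comp}
Let $1\leq a,b<\infty$, $f,g\in\mathcal{R}$ and $f^{a}\preceq g^{a}$. Assume either that $a=b=1$, or that $K:L^{a}\rightarrow L^{b}$ is bounded and attains its norm at $f$. Then $(Kf)^{b}\preceq(Kg)^{b}$.
\end{proposition}

\begin{proof}
Fix $B=B_{r}$ and normalize $g$ so that $\int_{B}g^{a}=\int_{B}f^{a}$. The assumption $f^{a}\preceq g^{a}$ gives
\begin{equation}
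\int_{B\setminus B_{t}}(g^{a}-f^{a})\geq0\ \text{ for }0\leq t\leq r,\qquad g\geq f\ \text{ outside }B.\label{tails}
\end{equation}
Write $Kg=Kf+D+E$, where $D=K((g-f)\chi_{B})$ and $E=K((g-f)\chi_{\R^{n}\setminus B})$.

We have $g-f=\vartheta\cdot(g^{a}-f^{a})$, where
\[
\vartheta=\Big(a\int_{0}^{1}((1-t)f+tg)^{a-1}dt\Big)^{-1}
\]
is positive and radially nondecreasing. For $|x|\geq r$,
\[
D(x)=\int_{B}\overline{K}(|y|,|x|)\,\vartheta(y)\,(g^{a}-f^{a})(y)\,dy\geq0.
\]
Indeed, by (\ref{sub}) the superlevel sets of $\overline{K}\vartheta$ are shells $B\setminus B_{t}$, and (\ref{tails}) applies to each of them.

Next we claim $\int_{\R^{n}}\big((Kf+D)^{b}-(Kf)^{b}\big)\leq0$. If $a=b=1$, this integral is $\int_{B}(g-f)=0$. In the other case, $Kf+D$ is the image of $g\chi_{B}+f\chi_{\R^{n}\setminus B}$, which has the same $L^{a}$ norm as $f$. This proves the claim. As $D\geq0$ outside $B$, we obtain
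\[
|Kf+D|_{L^{b}(B)}\leq|Kf|_{L^{b}(B)}.
\]

On $\overline{B}$ the function $E$ is nonnegative and nondecreasing, while $Kf$ is nonincreasing. So $E\leq\frac{E(r)}{Kf(r)}Kf$ there. By Minkowski's inequality and $D(r)\geq0$,
\[
|Kg|_{L^{b}(B)}\leq\Big(1+\frac{E(r)}{Kf(r)}\Big)|Kf|_{L^{b}(B)}\leq\frac{Kg(r)}{Kf(r)}\,|Kf|_{L^{b}(B)}.
\]
This is the inequality $\sigma_{(Kf)^{b}}(r)\leq\sigma_{(Kg)^{b}}(r)$.
\end{proof}

To produce solutions we use the power method of \cite{B} (compare \cite{Lu}) and a compactness argument as in \cite{Li}. Given $U_{k}\geq0$ with $|U_{k}|_{p+1}=1$, define $A_{k},B_{k}>0$ and $V_{k},W_{k}$ by
\[
A_{k}V_{k}=KU_{k}^{p},\quad B_{k}W_{k}=KV_{k}^{q},\quad|V_{k}|_{q+1}=|W_{k}|_{p+1}=1.
\]
H\"{o}lder's inequality shows
\begin{equation}
A_{k}=B_{k}\langle U_{k}^{p},W_{k}\rangle\leq B_{k}=\langle V_{k}^{q},KW_{k}^{p}\rangle\leq|KW_{k}^{p}|_{q+1}\leq S.\label{mono}
\end{equation}

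\begin{proposition}\label{limit}
Assume the $U_{k}$ are radial and nonincreasing, and $A_{k},B_{k}$ have a common limit $A>0$. Then a subsequence of $U_{k}$ converges in $L^{p+1}$ to a positive multiple of $u$, where $(u,v)$ is a solution. Moreover, a ground state exists.
\end{proposition}

\begin{proof}
The $V_{k}$ are radial and nonincreasing. By (\ref{young}) they are bounded in $L^{b_{1}}\cap L^{b_{2}}$ for some $b_{1}<q+1<b_{2}$. Hence $V_{k}\leq C\min\{|x|^{-n/b_{1}},|x|^{-n/b_{2}}\}\in L^{q+1}$. By Helly's theorem, along a subsequence $V_{k}\rightarrow V$ in $L^{q+1}$, and so $W_{k}\rightarrow U=KV^{q}/A$ in $L^{p+1}$.

Now (\ref{mono}) gives $\langle U_{k}^{p},U\rangle\rightarrow1$. By uniform convexity $U_{k}^{p}\rightarrow U^{p}$ in $L^{(p+1)/p}$. Thus $U_{k}\rightarrow U$ in $L^{p+1}$ and $AV=KU^{p}$. Since $pq\neq1$, suitable multiples of $U$ and $V$ solve (\ref{sys}).

By the Riesz rearrangement inequality we can choose radial nonincreasing $U_{k}$ with $A_{k}\rightarrow S$. Then $B_{k}\rightarrow S$, and the solution obtained is a ground state.
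\end{proof}

\begin{proposition}\label{third}
Let $(u_{i},v_{i})$, $i=1,2$, be solutions. Assume either that $q\geq1$ or that both are ground states. Then there is a solution $(u,v)$ such that $u\in\mathcal{C}$ and $u_{i}^{p+1}\preceq u^{p+1}$ for $i=1,2$.
\end{proposition}

\begin{proof}
Put $d=p$ if $q\geq1$ and $d=p+1$ otherwise, and let $\phi_{i}=u_{i}^{d}$. In the first case $u_{i}\in L^{1}$. In the second, $u_{i}=Kv_{i}^{q}\in L^{(q+1)/q}$. So in both cases $u_{i}\in L^{t}$ for some $t<d$, and by monotonicity $\phi_{i}(r)\leq Cr^{-n-2\kappa}$ for some $\kappa>0$. Using also (\ref{strict}), we find for every $R$ a constant $c_{R}'>0$ such that
\[
\sigma_{\phi_{i}}(r)\leq1-c_{R}'r^{2}\ \text{ for }r\leq R,\qquad\sigma_{\phi_{i}}(r)\leq Cr^{-2\kappa}\ \text{ for }r\geq1.
\]
For $0<\varepsilon\leq1$ the function $\phi=(1+\varepsilon^{2}|x|^{2})^{-(n+\kappa)/2}$ lies in $\mathcal{C}\cap L^{1}$, and
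\[
\sigma_{\phi}(r)\geq\max\{1-C\varepsilon^{2}r^{2},\,c(1+r)^{-\kappa}\}
\]
with $c,C$ independent of $\varepsilon$. Taking first $R$ large and then $\varepsilon$ small, we get $\phi_{i}\preceq\phi$ for $i=1,2$.

Let $U_{0}$ be the multiple of $\phi^{1/d}$ with unit $L^{p+1}$ norm, and put $U_{k+1}=W_{k}$. By Proposition \ref{heat}, all $U_{k},V_k$ are in $\mathcal{C}$. We show by induction that $u_{i}^{d}\preceq U_{k}^{d}$. If $q\geq1$, we alternate the first case of Proposition \ref{comp} with (\ref{power}):
\[
u_{i}^{p}\preceq U_{k}^{p}\ \Rightarrow\ v_{i}\preceq V_{k}\ \Rightarrow\ v_{i}^{q}\preceq V_{k}^{q}\ \Rightarrow\ u_{i}\preceq U_{k+1}\ \Rightarrow\ u_{i}^{p}\preceq U_{k+1}^{p}.
\]
If $q<1$, the solutions are ground states. So $K:L^{(p+1)/p}\rightarrow L^{q+1}$ attains its norm $S$ at $u_{i}^{p}$, and $K:L^{(q+1)/q}\rightarrow L^{p+1}$ attains it at $v_{i}^{q}$. The second case of Proposition \ref{comp} gives
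\[
u_{i}^{p+1}\preceq U_{k}^{p+1}\ \Rightarrow\ v_{i}^{q+1}\preceq V_{k}^{q+1}\ \Rightarrow\ u_{i}^{p+1}\preceq U_{k+1}^{p+1}.
\]
In view of (\ref{power}), we have $u_{i}^{p+1}\preceq U_{k}^{p+1}$ for all $k$ in both cases.

By (\ref{mono}), $0<A_{k}\leq B_{k}\leq A_{k+1}\leq S$, so Proposition \ref{limit} applies. The log-convexity and the monotonicity of $\int_{B_{r}}U_{k}^{p+1}\big/\int_{B_{r}}u_{i}^{p+1}$ both pass to the limit.
\end{proof}

\section{Comparable solutions coincide\label{sec5}}

We first show that a certain quotient has the same value at all solutions. After that we show it is strictly increased by passing to a flatter function in $\mathcal{C}$. From here on $f_{\tau}(x)=f(\tau x)$.

\begin{proposition}\label{poh}
Every solution satisfies $\langle u^{p},Mu\rangle=\big(s-\frac{n\delta}{2}\big)\int u^{p+1}$.
\end{proposition}

\begin{proof}
Let $f=u^{p}$, $g=v^{q}$, $N=\int u^{p+1}$ and $I(\tau)=\langle f_{\tau},Kg_{\tau}\rangle=\tau^{-n}\langle f,K^{\tau}g\rangle$. By (\ref{dil}) with $1/a=1-\delta$,
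\[
I'(1)=-nN-2sN+2\langle f,Mu\rangle.
\]
We compute this derivative in a second way. For $1<\tau\leq2$,
\[
I(1)-I(\tau)=\langle f-f_{\tau},u\rangle+\langle g-g_{\tau},Kf_{\tau}\rangle.
\]
The measures $(u^{p+1}-u_{\tau}^{p+1})dx/(\tau-1)$ are positive, and their total mass tends to $nN$ as $\tau\downarrow1$. Their mass outside $B_{R}$ is at most $C\big(R^{n}u(R)^{p+1}+\int_{|x|>R}u^{p+1}\big)$, which is small for large $R$. Moreover
\[
(f-f_{\tau})u=h(u_{\tau}/u)\,(u^{p+1}-u_{\tau}^{p+1}),\qquad h(t)=\frac{1-t^{p}}{1-t^{p+1}},
\]
where $0\leq h(u_\tau/u)\leq1$ and $h(u_{\tau}/u)\rightarrow1-\beta$ locally uniformly. Hence $\langle f-f_{\tau},u\rangle/(\tau-1)\rightarrow n(1-\beta)N$.

We also have $0\leq Kf_{\tau}/v\leq1$, and $Kf_{\tau}/v\rightarrow1$ locally uniformly. So the same reasoning gives $\langle g-g_{\tau},Kf_{\tau}\rangle/(\tau-1)\rightarrow n(1-\gamma)N$. Thus $I'(1)=-n(1+\delta)N$, and the identity follows.
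\end{proof}

For $u\in\mathcal{R}$ define the continuous radial function
\[
Q_{u}=(1-\beta)\frac{Mu}{u}+\beta\frac{Mu^{p}}{u^{p}}.
\]
Let $d\nu=u^{p+1}dx$. For radial $w$, let $\overline{w}(r)$ be its average over $B_{r}$ with respect to $\nu$. If $w,z$ are continuous and radial, differentiation in $R$ shows
\begin{equation}
\int_{B_{R}}wz\,d\nu=\nu(B_{R})\,\overline{w}(R)\,\overline{z}(R)+\int_{B_{R}}(w-\overline{w})(z-\overline{z})\,d\nu.\label{cov}
\end{equation}
We will also use the elementary inequality
\begin{equation}
t_{1}^{p}t_{2}\leq(1-\beta)t_{1}^{p+1}+\beta t_{2}^{p+1}\quad\text{for }t_{1},t_{2}>0,\label{amgm}
\end{equation}
which is strict unless $t_{1}=t_{2}$.

\begin{proposition}\label{average}
If $u\in\mathcal{C}$ vanishes at infinity, then $Q_{u}(r)>\overline{Q_{u}}(r)$ for all $r>0$.
\end{proposition}

\begin{proof}
Let $B=B_{r}$ and $B'=\R^{n}\setminus B$. A supporting line of $\log u(\sqrt{\rho})$ at $\rho=r^{2}$ gives a Gaussian $G=ce^{-b|x|^{2}}$ with $G\leq u$ and $G(r)=u(r)$. Here $b>0$ because $u$ vanishes at infinity. From
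\[
\frac{H_{t}G}{G}=(1+4bt)^{-n/2}\exp\frac{4b^{2}t|x|^{2}}{1+4bt}
\]
and the same formula for $G^{p}$, we see that $Q_{G}$ is strictly increasing in $|x|$.

Write $Q_{u}=Q_{1}+Q_{2}$ with
\begin{align*}
Q_{1}&=(1-\beta)\frac{M(u\chi_{B}+G\chi_{B'})}{u}+\beta\frac{M(u^{p}\chi_{B}+G^{p}\chi_{B'})}{u^{p}},\\
Q_{2}&=(1-\beta)\frac{M((u-G)\chi_{B'})}{u}+\beta\frac{M((u^{p}-G^{p})\chi_{B'})}{u^{p}}.
\end{align*}
By (\ref{sub}), $Q_{2}$ is nondecreasing on $\overline{B}$. Hence $\overline{Q_{2}}(r)\leq Q_{2}(r)$. For the other part,
\begin{align*}
\int_{B}Q_{1}\,d\nu={}&\int_{B}\int_{B}M(x-y)u(x)^{p}u(y)\,dxdy\\
&+(1-\beta)\int_{B}u^{p}M(G\chi_{B'})+\beta\int_{B}u\,M(G^{p}\chi_{B'}).
\end{align*}
Put $w=u/G\geq1$. In the double integral apply (\ref{amgm}) to $w(x)^{p}w(y)$. In the other two integrals use $w^{p}\leq w^{p+1}$ and $w\leq w^{p+1}$. This gives
\[
\int_{B}Q_{1}\,d\nu\leq\int_{B}w^{p+1}\big((1-\beta)G^{p}MG+\beta\,G\,MG^{p}\big)=\int_{B}Q_{G}\,d\nu<Q_{G}(r)\nu(B).
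\]
Finally $Q_{G}(r)\leq Q_{1}(r)$, since $G\leq u$ with equality at $r$.
\end{proof}

\begin{proof}[Proof of the uniqueness statements in Theorem \ref{main}]
Let $u_{1},u_{2},u$ be as in Proposition \ref{third}. Put $d\nu=u^{p+1}dx$ and $c_{0}=s-\frac{n\delta}{2}$. Since $\int Q_{u}\,d\nu=\langle u^{p},Mu\rangle$, Proposition \ref{poh} shows that $\overline{Q_{u}}(R)\rightarrow c_{0}$ as $R\rightarrow\infty$.

Let $w=(u_{i}/u)^{p+1}$. The relation $u_{i}^{p+1}\preceq u^{p+1}$ says that $w\leq\overline{w}$. So (\ref{cov}) and Proposition \ref{average} give
\[
\int wQ_{u}\,d\nu\leq c_{0}\int u_{i}^{p+1}.
\]
On the other hand, by Proposition \ref{poh} for $u_{i}$ and (\ref{amgm}),
\begin{align*}
c_{0}\int u_{i}^{p+1}&=\iint M(x-y)u_{i}(x)^{p}u_{i}(y)\,dxdy\\
&\leq\iint M(x-y)u(x)^{p}u(y)\big((1-\beta)w(x)+\beta w(y)\big)dxdy=\int wQ_{u}\,d\nu.
\end{align*}
Hence equality holds, and since $M>0$ the function $w$ is constant. If $u_{i}=cu$, then (\ref{sys}) gives $c=c^{pq}$, so $c=1$. Thus $u_{1}=u=u_{2}$ and $v_{1}=v_{2}$. As a ground state exists, this proves (i) and the first assertion of (ii). It also shows that the ground state has $u\in\mathcal{C}$.
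\end{proof}

\section{The solution is nondegenerate\label{sec6}}

It remains to study (\ref{lin}) for $q\geq1$. For radial functions this is done with linear versions of the preceding arguments.

\begin{proof}[End of the proof of Theorem \ref{main}]
By Proposition \ref{reg}, the pairs $(\partial_{i}u,\partial_{i}v)$ solve (\ref{lin}). Let $(\varphi,\psi)$ be any solution in $L^{2}$. After subtracting a combination of these pairs we may assume $\int u^{p-1}\varphi\nabla u=0$. We must show $\varphi=0$.

First we prove that $\varphi$ is radial. Fix a unit vector $e$, and let $\varphi_{o},\psi_{o}$ be the odd parts under reflection in $e^{\perp}$. On $\Sigma=\{x\cdot e<0\}$ they solve (\ref{lin}) with the positive symmetric kernel in (\ref{refl}). So does $(\partial_{e}u,\partial_{e}v)$, which is nonnegative and hence positive on $\Sigma$. Therefore
\[
\int_{\Sigma}pu^{p-1}\partial_{e}u\,|\varphi_{o}|\leq\int_{\Sigma}qv^{q-1}\partial_{e}v\,|\psi_{o}|\leq\int_{\Sigma}pu^{p-1}\partial_{e}u\,|\varphi_{o}|.
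\]
Equality forces $\varphi_{o}$ to have one sign in $\Sigma$, and then the orthogonality gives $\varphi_{o}=0$. So $\varphi$ and $\psi$ are radial.

Let $d\nu=u^{p+1}dx$ and $d\nu'=v^{q+1}dx$. Let $X\subset L^{2}(\nu)$ and $X'\subset L^{2}(\nu')$ be the subspaces of radial functions with zero integral. Put
\[
Pw=\frac{K(u^{p}w)}{v},\qquad P^{\ast}z=\frac{K(v^{q}z)}{u}.
\]
These operators are adjoint to each other and preserve integrals. They are bounded by Jensen's inequality. The function $w=\varphi/u$ lies in $L^2(\nu)$ and satisfies $w=pqP^{\ast}Pw$. Integrating this equation shows $w\in X$. Since $(u,v)$ is a ground state, the quotient $|Kf|_{q+1}/|f|_{(p+1)/p}$ is maximal at $u^{p}$. We expand it to second order at $f=u^{p}(1+\varepsilon z)$, with $z\in X$ bounded, and get by density
\begin{equation}
pq\,|Pz|_{X'}^{2}\leq|z|_{X}^{2}\quad\text{for all }z\in X.\label{second}
\end{equation}
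Equality holds exactly when $z=pqP^{\ast}Pz$.

The map $z\mapsto z-\overline{z}$ is an isometry of $X$ onto the radial functions in $L^{2}(\nu)$. In the variable $t=\nu(B_{r})/\nu(\R^{n})$ this is a known property of the Ces\`{a}ro operator \cite{BHS}. The isometry follows from (\ref{cov}) and Hardy's inequality, and the inverse is $Z\mapsto Z(t)-\int_{t}^{1}Z(y)\frac{dy}{y}$. Let $X_{+}=\{z\in X:z\geq\overline{z}\}$, and define $X_{+}'$ in the same way with $\nu'$. Two elements of such a cone have a nonnegative inner product.

We claim $PX_{+}\subset X_{+}'$. Let $z\in X_{+}$, so that $\overline{z}$ is nondecreasing. Fix $B=B_{r}$ and put $c=\overline{z}(r)$. Then $\int_{B\setminus B_{t}}(z-c)d\nu\geq0$ for $t\leq r$, and $z\geq c$ outside $B$. Write $Pz=c+(D+E)/v$ with
\[
D=K\big(u^{p}(z-c)\chi_{B}\big),\qquad E=K\big(u^{p}(z-c)\chi_{\R^{n}\setminus B}\big).
\]
As in Proposition \ref{comp}, now with $\vartheta=1/u$, we have $D\geq0$ outside $B$, and $E/v$ is nondecreasing on $\overline{B}$. Also $\int v^{q}D=\int_{B}(z-c)d\nu=0$, so $\int_{B}v^{q}D\leq0$. Hence for almost every $r$ the $\nu'$-average of $Pz$ over $B$ is at most $c+E(r)/v(r)\leq Pz(r)$. This proves the claim.

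Suppose $w\neq0$. Splitting $w-\overline{w}$ into its positive and negative parts, we write $w=w_{1}-w_{2}$ with orthogonal $w_{1},w_{2}\in X_{+}$. Then $w_{1}+w_{2}$ has the same norm as $w$, and by the claim $|P(w_{1}+w_{2})|_{X'}\geq|Pw|_{X'}$. So $w_{1}+w_{2}$ also gives equality in (\ref{second}). We may therefore assume $0\neq w\in X_{+}$, and redefine $\varphi=uw$, $\psi=pvPw$.

This pair solves (\ref{lin}). It lies in $L^{2}$ because $u^{p}w\in L^{2}$, and repeated use of (\ref{young}) shows that it is bounded and continuous. Let $\eta=pu^{p-1}\varphi$ and $\zeta=qv^{q-1}\psi$, so that $\langle\eta,u\rangle=\langle\zeta,v\rangle=0$. From $u_{\tau}=K^{1/\tau}v_{\tau}^{q}$ and $v_{\tau}=K^{1/\tau}u_{\tau}^{p}$ we get
\[
\langle\varphi,pu^{p-1}u_{\tau}-u_{\tau}^{p}\rangle+\langle\psi,qv^{q-1}v_{\tau}-v_{\tau}^{q}\rangle=\langle\eta,(K^{1/\tau}-K)v_{\tau}^{q}\rangle+\langle\zeta,(K^{1/\tau}-K)u_{\tau}^{p}\rangle.
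\]
Both sides vanish at $\tau=1$. As $\tau\downarrow1$ we have $u_{\tau}\rightarrow u$ uniformly and $|u-u_{\tau}|_{1}=(1-\tau^{-n})|u|_{1}$. Hence
\[
|u_{\tau}^{p}-u^{p}-pu^{p-1}(u_{\tau}-u)|_{1}=o(\tau-1),
\]
and likewise for $v$. So the left side above is $o(\tau-1)$. Applying (\ref{dil}) to the right side, we obtain
\[
0=\langle\eta,Mu\rangle+\langle\zeta,Mv\rangle=p\langle u^{p-1}\varphi,Mu\rangle+\langle\varphi,Mu^{p}\rangle=(p+1)\int wQ_{u}\,d\nu.
\]
All these integrals converge absolutely. Letting $R\rightarrow\infty$ in (\ref{cov}) gives
\[
\int(w-\overline{w})(Q_{u}-\overline{Q_{u}})\,d\nu=0.
\]
Since $w\geq\overline{w}$ and $u\in\mathcal{C}$, Proposition \ref{average} yields $w=\overline{w}$. By the isometry $w=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The assumption on $p$ is (\ref{range}) with $q=p$. If $(u,v)$ is the solution centered at the origin, then so is $(v,u)$. Hence $u=v$, and $u\in H^{1}$ solves (\ref{eq}). Conversely, a positive solution $u\in H^{s}\subset L^{p+1}$ of (\ref{eq}) gives the solution $(u,u)$ of (\ref{sys}). Finally, $\varphi\in L^2$ lies in $H^s$ and in the kernel of $L-pu^{p-1}$ if and only if $(\varphi,\varphi)$ solves (\ref{lin}). Theorem \ref{main}(ii) completes the proof.
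\end{proof}

\begin{thebibliography}{XZZ}

\bibitem[B]{B} D. W. Boyd, The power method for $\ell^{p}$ norms, \emph{Linear Algebra Appl.} \textbf{9} (1974), 95--101.

\bibitem[BHS]{BHS} A. Brown, P. R. Halmos and A. L. Shields, Ces\`{a}ro operators, \emph{Acta Sci. Math. (Szeged)} \textbf{26} (1965), 125--137.

\bibitem[CW]{CW} R. Chen and J. Wang, Uniqueness and nondegeneracy of positive solutions for a quadratic Schr\"{o}dinger system, arXiv:2612.05010.

\bibitem[CLO]{CLO} W. Chen, C. Li and B. Ou, Classification of solutions for an integral equation, \emph{Comm. Pure Appl. Math.} \textbf{59} (2006), 330--343.

\bibitem[FW]{FW} M. M. Fall and T. Weth, Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations, preprint (2023).

\bibitem[FL]{FL} R. L. Frank and E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, \emph{Acta Math.} \textbf{210} (2013), 261--318.

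\bibitem[FLS]{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, \emph{Comm. Pure Appl. Math.} \textbf{69} (2016), 1671--1726.

\bibitem[H]{H} F. Hang, On the integral systems related to Hardy-Littlewood-Sobolev inequality, \emph{Math. Res. Lett.} \textbf{14} (2007), 373--383.

\bibitem[KPB]{KPB} S. Karlin, F. Proschan and R. E. Barlow, Moment inequalities of P\'{o}lya frequency functions, \emph{Pacific J. Math.} \textbf{11} (1961), 1023--1033.

\bibitem[K]{K} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^{p}=0$ in $\R^{n}$, \emph{Arch. Rational Mech. Anal.} \textbf{105} (1989), 243--266.

\bibitem[Li]{Li} E. H. Lieb, Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities, \emph{Ann. of Math.} \textbf{118} (1983), 349--374.

\bibitem[Lu]{Lu} H. Lu, Uniqueness of extremizers and convergence of the Euler--Lagrange iteration for the critical Hardy--Littlewood--Sobolev inequality, arXiv:2611.08222.

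\bibitem[M]{M} \emph{Nondegeneracy and uniqueness of positive finite-energy solutions of the Lane--Emden system with positive mass}, arXiv:2612.27695.

\bibitem[SSV]{SSV} R. L. Schilling, R. Song and Z. Vondra\v{c}ek, \emph{Bernstein functions: theory and applications}, 2nd ed., De Gruyter, 2012.

\bibitem[SS]{SS} M. Shaked and J. G. Shanthikumar, \emph{Stochastic orders}, Springer, 2007.

\bibitem[SZZ]{SZZ} X. Su, C. Zhang and J. Zhang, Uniqueness of positive solutions of mixed Laplacian and fractional Laplacian in $\R$, arXiv:2611.12035.

\bibitem[VV]{VV} J. L. V\'{a}zquez and B. Volzone, Symmetrization for linear and nonlinear fractional parabolic equations of porous medium type, \emph{J. Math. Pures Appl.} \textbf{101} (2014), 553--582.

\bibitem[XZZ]{XZZ} J. Xia, C. Zhang and X. Zhang, Positive solutions to the nonlinear Choquard equation: symmetry, uniqueness, and nondegeneracy, arXiv:2611.05138.

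\end{thebibliography}
\end{document}
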